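\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\VV}{\mathbb V}
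\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\bK}{\mathbf K}\newcommand{\bI}{\mathbf I}
\newcommand{\fg}{\mathfrak g}\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}\newcommand{\fC}{\mathfrak C}
\newcommand{\sH}{\mathsf H}\newcommand{\WG}{\mathsf W}
\newcommand{\pur}{\mathrm{pur}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\rs}{\mathrm{rs}}\newcommand{\st}{\mathrm{st}}
\newcommand{\raw}{\mathrm{raw}}
\newcommand{\hor}{\mathrm{hor}}\newcommand{\ver}{\mathrm{ver}}
\newcommand{\Hk}{\mathrm{Hk}}\newcommand{\AJ}{\mathrm{AJ}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\tl}[1]{[\![#1]\!]}\newcommand{\lr}[1]{(\!(#1)\!)}
\newcommand{\ptau}{{}^{p}\!\tau}
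\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The perverse filtration is local]{A local formula for the perverse
filtration on affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected almost simple group and let $\gamma$ be an
integral regular semisimple element of its loop Lie algebra. Yun defined
a perverse filtration on the pure part of the stable cohomology of the
affine Springer fiber of $\gamma$. His construction realizes that fiber
inside a Hitchin fibration, and he left open whether the filtration
depends on the realization.

We prove that it does not, for every $G$ and every $\gamma$, in
characteristic zero or greater than twice the Coxeter number. More
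generally, we prove that Ng\^o's product formula respects perverse
filtrations: on the pure stable cohomology of any elliptic Hitchin fiber,
the perverse filtration is the tensor product of the degree filtration of
an abelian variety and of filtrations that depend only on the
singularities.

The proof uses an operator $F$ of degree $-2$, obtained by making a Hecke
modification at a moving point and integrating over the curve. Its
commutator with the determinant class determines the perverse filtration.
A residue theorem writes $F$, modulo the abelian variety, as a sum of
explicit operators attached to the singular points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}\label{sec:intro}

\subsection{A global filtration on a local space}\label{subsec:setting}

Let $k$ be an algebraically closed field and $G$ a simply connected
almost simple group over $k$. Write $\fg$ for its Lie algebra, $T$ for a
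maximal torus, $r$ for the rank, $\WG$ for the Weyl group and
$\chi:\fg\to\fc$ for the adjoint quotient. We assume that the
characteristic of $k$ is zero or greater than twice the Coxeter number.
Put $\cO=k\tl t$.

\emph{The local side.} Let $\bK\subset LG$ be either the arc group $L^+G$
or the standard Iwahori subgroup $\bI$. Let $\gamma\in\fg\lr t$ be regular
semisimple and \emph{integral}, meaning that $\chi(\gamma)\in\fc(\cO)$.
Its \emph{affine Springer fiber} \cite{KL88} is the reduced ind-scheme
\[
 \cX_\gamma=\{\,g\in LG/\bK:\ \Ad(g^{-1})\gamma\in\Lie\bK\,\}.
\]
It has finite dimension $d_\gamma$, and the loop group of the centralizer
$T_\gamma$ of $\gamma$ acts on it. We study the finite-dimensional space
\begin{equation}\label{eq:V}
 V_\gamma=\bigoplus_jV_\gamma^j,\qquad
 V^j_\gamma=\Gr^W_jH^j(\cX_\gamma)^{\pi_0(LT_\gamma)},
\end{equation}
the pure part of the stable cohomology. The dual of the relative
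determinant of the lattices $\Ad(g)\fg(\cO)$ and $\fg(\cO)$ is a line
bundle on $LG/\bK$. Its first Chern class $\eta$ acts on $V_\gamma$ by cup
product.

\emph{The global side.} Let $X$ be a smooth connected projective curve,
$x\in X$ a point and $\cL$ a line bundle with $\deg\cL>2g(X)$. Let $\cA$
be the elliptic locus of the Hitchin base for $\cL$-twisted $G$-Higgs
bundles. Let $f:\cM\to\cA$ be the Hitchin map for such bundles with a
compatible Borel reduction at $x$, and let $d$ be its relative dimension.
A Picard stack acts on $\cM$ over $\cA$. We write $\cK$ for the
\emph{stable} summand of $Rf_*\Ql$, on which the component groups of this
Picard stack act trivially. For $a\in\cA(k)$ put
\[
 \sH_a=\bigoplus_j\Gr^W_j\cK^j_a .
\]
The \emph{perverse filtration} $P_i\sH_a$ is the image of the stalk of
$\ptau_{\le\dim\cA+i}\cK$ at $a$.

\emph{The product formula.} Let $S\subset X$ be a finite set containing $x$
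and all points at which $a$ is not regular semisimple. Fix an everywhere
regular Higgs bundle with characteristic $a$. For $v\in S$, choose a formal
coordinate at $v$ and trivialize $\cL$ and this bundle on the formal disk.
The Higgs field becomes an element $\gamma_v\in\fg(\cO)$. Take $\bK=\bI$ at
$v=x$ and $\bK=L^+G$ at the other points. Ng\^o's product formula gives an
abelian variety $A$ and an isomorphism
\begin{equation}\label{eq:product}
 \sH_a\ \cong\ H^*(A)\otimes\bigotimes_{v\in S}V_{\gamma_v};
\end{equation}
see Proposition~\ref{prop:factor}.

\subsection{The independence question}\label{subsec:question}

Given $\gamma$, with $\bK=\bI$, Yun \cite[\S3]{Yun26} chooses
\emph{global data} $(X,x,\cL,a)$ such that $a$ agrees with $\chi(\gamma)$
to high order at $x$ and is transverse to the discriminant elsewhere. Then
\eqref{eq:product} reads $\sH_a\cong H^*(A)\otimes V_\gamma$, and
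$P_\bullet$ induces a filtration on the factor $V_\gamma$. Yun proves that
this filtration satisfies hard Lefschetz for $\eta$, and uses it to study
the Weyl group action on the top cohomology of $\cX_\gamma$. In
\cite[\S1.7]{Yun26} he raises, and leaves open, the question whether the
filtration is independent of the global data.

The Lefschetz property does not settle the question, because different
filtrations of one space can satisfy hard Lefschetz for the same operator.
There is also no evident map between the Hitchin fibrations of two
unrelated curves. The closest earlier work is as follows.
\begin{itemize}[leftmargin=2em]
\item For compactified Jacobians of integral locally planar curves, which
include the elliptic Hitchin fibers of $\mathrm{GL}_n$, Maulik--Yun
\cite{MY14} and Migliorini--Shende \cite{MS13} express the perverse graded
pieces through Hilbert schemes of points. Maulik and Yun show that the
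filtration does not depend on the deformation of the curve, and Rennemo
\cite{Ren18} splits it by a grading built from the Hilbert schemes. Yuan
\cite{Yua26} shows that it is opposite to the Lefschetz filtration. These
results concern type $A$.
\item For general $G$ and homogeneous elliptic $\gamma$, Oblomkov and Yun
\cite{OY16} construct a perverse filtration from a particular Hitchin
fibration over a weighted projective line.
\item Yun \cite{Yun11,Yun12} constructs Hecke operators at a moving point
on the parabolic Hitchin complex, and describes them and the determinant
class on smooth fibers. For Jacobians, the Pontryagin product with the
curve is a member of an $\mathfrak{sl}_2$-triple; see Polishchuk
\cite{Pol07}.
\item Hausel--Mellit--Minets--Schiffmann \cite[\S8]{HMMS} and Su
\cite[\S3]{Su26} identify filtrations with the eigenspace filtration of a
commutator in their proofs of $P=W$. We use the elementary part of their
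criterion (Lemma~\ref{lem:eigen}). Su's lowering operator is also an
integral over a moving point, and is normalized by the Weyl average that
we use in Lemma~\ref{lem:smooth}.
\end{itemize}

\subsection{Main results}\label{subsec:results}

Fix a cocharacter $\lambda\in X_*(T)$ with trivial stabilizer in $\WG$. Put
\begin{equation}\label{eq:c}
 \kappa=\sum_{\alpha\in\Phi}\alpha\otimes\alpha,\qquad
 c=|\WG|\,\kappa(\lambda,\lambda)/r,
\end{equation}
where $\Phi$ is the root system. For each morphism $y:Y\to\cX_\gamma$ from
a smooth connected projective variety, Section~\ref{sec:local} defines
maps $\Psi_y^\hor,\Psi_y^\ver:V^j_\gamma\to H^{j-2}(Y)$. Their definitions
use no global data.

\begin{mainthm}[The local filtration]\label{thm:A}
For every integral regular semisimple $\gamma$ and either choice of $\bK$,
there is a unique endomorphism $F_\gamma$ of $V_\gamma$, of degree $-2$,
such that
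\begin{equation}\label{eq:local-formula}
 y^*F_\gamma(\xi)=c^{-1}\bigl(\Psi_y^\hor(\xi)+\Psi_y^\ver(\xi)\bigr)
\end{equation}
for all $y$ and $\xi$. The commutator $H_\gamma=[\eta,F_\gamma]$ is
diagonalizable, has integer eigenvalues in $[-d_\gamma,d_\gamma]$, and acts
on $V^0_\gamma$ by $-d_\gamma$. The filtration
\begin{equation}\label{eq:Ploc}
 P^\loc_iV_\gamma=\bigoplus_{m\le i-d_\gamma}\ker(H_\gamma-m)
\end{equation}
satisfies $\eta P_i^\loc\subset P_{i+2}^\loc$ and
$F_\gamma P_i^\loc\subset P_{i-2}^\loc$, and $\eta^i$ induces an
isomorphism $\Gr_{d_\gamma-i}\to\Gr_{d_\gamma+i}$ for each $i\ge0$.
\end{mainthm}

\begin{mainthm}[The filtered product formula]\label{thm:B}
For every $(X,x,\cL)$ as above and every $a\in\cA(k)$, the
isomorphism~\eqref{eq:product} identifies
\begin{equation}\label{eq:thmB}
 P_i\sH_a=\sum_{j+\sum_vi_v=i}H^j(A)\otimes
 \bigotimes_{v\in S}P^\loc_{i_v}V_{\gamma_v}.
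\end{equation}
\end{mainthm}

The case of a single singular point answers Yun's question.

\begin{maincor}[Independence of the global data]\label{cor:C}
For every choice of global data, Yun's perverse filtration on $V_\gamma$ is
$P^\loc_\bullet$.
\end{maincor}

\begin{maincor}[Invariance]\label{cor:D}
The filtration $P^\loc_\bullet$ does not depend on $\lambda$ or on the other
choices made in Section~\ref{sec:local}. It is compatible with conjugation
of $\gamma$, with multiplication of $\gamma$ by a unit of $\cO$, and with
continuous $k$-automorphisms of $\cO$.
\end{maincor}

All four statements are proved in Section~\ref{sec:proof}.

\begin{remark}\label{rem:scope}
(1) The element $\gamma$ need not be elliptic, homogeneous or
topologically nilpotent. In Theorem~\ref{thm:B} the point $a$ may have any
number of singularities.

(2) Like Yun's filtration, our results concern pure parts. If the stable
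cohomology of the Hitchin fiber is pure, Theorem~\ref{thm:B} describes all
of it. We make no assertion about classes of lower weight.

(3) The eigenspaces of $H_\gamma$ split the filtration. We do not claim that
this splitting is independent of $\lambda$, or that
$(\eta,H_\gamma,F_\gamma)$ is an $\mathfrak{sl}_2$-triple before passing to
the associated graded space.
\end{remark}

\subsection{Strategy of the proof}\label{subsec:strategy}

\emph{The global operator} (\S\ref{sec:global}). At a point $q\in X$ where
the Higgs field is regular semisimple, the conjugates of $\lambda$ give
$|\WG|$ modifications of a Higgs bundle. We extend them to a cycle over all
of $X$ by taking a closure in a space of jets of Higgs fields. Integration
over $q$ gives a morphism $F:\cK\to\cK[-2]$. On a smooth fiber, its
commutator with the determinant class acts on $H^i$ by $i-d$. The support
theorem extends this identity to every fiber, so the commutator determines
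$P_\bullet\sH_a$.

\emph{Removing the abelian variety} (\S\S\ref{sec:linear}--\ref{sec:factor}).
Cap product with $H_1(A)$ and cup product with $H^1(A)$ generate a Clifford
algebra. This algebra forces $P_\bullet$ to be a tensor product of two
filtrations, one on $H^*(A)$ and one on $V=\bigotimes_vV_{\gamma_v}$. The
second is determined by the operator $F_V$ that $F$ induces on $V$.

\emph{Localization} (\S\S\ref{sec:local}--\ref{sec:localization}). It
remains to write $F_V$ as a sum of local operators. Over a test variety, the
Hecke cycle has vertical components, which lie over the points of $S$, and a
horizontal part, which dominates $X$. The vertical components are local by
construction. The horizontal part is swept out by a rational Abel--Jacobi
map to the Picard group. A weight argument shows that its contribution is a
sum of indices at the poles of this map, and the polar parts are given by a
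universal formula.

\begin{example}[The cusp]\label{ex:cusp}
Let $G=\mathrm{SL}_2$, $\bK=L^+G$ and
$\gamma=\left(\begin{smallmatrix}0&1\\t^3&0\end{smallmatrix}\right)$. Then
$\cX_\gamma\cong\PP^1$, the class $\eta$ has degree $4$, and the centralizer
acts through $\Ga$ with a dense orbit. Let $\lambda$ be the coroot, so that
$c=16$, and let $y$ be a point of the dense orbit. The two
maps~\eqref{eq:rho} are $z\mapsto\pm(2/z-2)$. Each sweeps out $\PP^1$ once,
so~\eqref{eq:hor} gives $\Psi_y^\hor(\eta)=4$. Theorem~\ref{thm:A} gives
$F_\gamma(\eta)=1$, hence $\Psi_y^\ver(\eta)=12$. The ratio $1:3$ reflects
the fact that multiplication by $2$ has degree $4$ on an elliptic curve and
degree $1$ on $\Ga$. Thus both terms of~\eqref{eq:local-formula} are needed.
\end{example}

\subsection{Organization}

Section~\ref{sec:background} lists the results that we quote, and
Section~\ref{sec:linear} contains the linear algebra.
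Section~\ref{sec:factor} establishes~\eqref{eq:product}.
Sections~\ref{sec:global} and~\ref{sec:local} construct the global and the
local operators, and Section~\ref{sec:localization} compares them.
Section~\ref{sec:proof} deduces the main results.

\subsection*{Conventions}
Cohomology has coefficients in $\Ql$, with $\ell$ invertible in $k$, and Tate
twists are omitted. The cohomology of an ind-projective scheme is the
inverse limit over its projective subschemes. If $p:\Gamma\to Y$ is proper
and $Y$ is smooth, $p_*$ denotes push-forward in Borel--Moore homology
followed by Poincar\'e duality on $Y$. We use refined Gysin maps and their
compatibility with cycle classes \cite[Chapters~6, 19 and~20]{Ful98},
\cite{Ols15}, also on Deligne--Mumford stacks \cite{Vis89}.

\section{Background}\label{sec:background}

\subsection{Weights}\label{subsec:weights}

We use Deligne's weight filtration $W_\bullet$ \cite{Del74,Del75}; over a
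general field it is defined by spreading out, as in \cite[\S2]{Yun26}. Maps
of geometric origin are strict for it. If $Z$ is proper, $H^j(Z)$ has
weights at most $j$, and we write $H^j(Z)_\pur$ for its quotient of weight
$j$. The following facts are standard.

\begin{proposition}\label{prop:weights}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{it:descent} For a surjection $Z'\to Z$ of proper varieties or
Deligne--Mumford stacks, cohomological descent gives an exact sequence
\[
 0\to H^j(Z)_\pur\to H^j(Z')_\pur\to H^j(Z'\times_ZZ')_\pur .
\]
In particular, by \cite{dJ96}, a pure class on a projective variety is
determined by its pullbacks to smooth connected projective varieties.
\item\label{it:group} Let $R\to Q$ be a homomorphism of connected
commutative algebraic groups with finite kernel. Suppose that $R$ is affine
and that the cokernel $A$ is an abelian variety. Then $H^*(Q)$ is the
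exterior algebra on its primitive part $H^1(Q)$, the map $H^*(A)\to H^*(Q)$
is injective, and $H^*(Q)\to H^*(R)$ is surjective. The weights of $H^j(Q)$
are at least $j$, and $W_jH^j(Y\times Q)=H^j(Y\times A)$ for every smooth
projective $Y$.
\end{enumerate}
\end{proposition}

The group $\pi_0(LT_\gamma)$ is finitely generated. By strictness, taking its
invariants commutes with $\Gr^W$, so $V_\gamma$ is also the space of
invariants in $H^*(\cX_\gamma)_\pur$.

\subsection{Affine Springer fibers}\label{subsec:asf}

Let $J_\gamma$ be the pullback of the regular centralizer group scheme along
$\chi(\gamma)$. It is a smooth $\cO$-model of $T_\gamma$. Its Lie algebra
$\fj_\gamma$ is the $\cO$-span of the gradients at $\gamma$ of basic
invariants $f_1,\dots,f_r$. Indeed, after conjugation $\gamma$ lies in the
Kostant section. Then $\fj_\gamma=\fg(\cO)\cap\Lie T_\gamma$, and the
gradients lie in this lattice and are independent modulo $t$. In particular
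$\gamma\in\fj_\gamma$.

We call $\gamma$ and $\gamma'$ \emph{equivalent} if $T_\gamma=T_{\gamma'}$
and $J_\gamma=J_{\gamma'}$ as models of this torus.

\begin{proposition}\label{prop:asf}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{it:R} The group $LT_\gamma$ acts on $\cX_\gamma$ through
$LT_\gamma/L^+J_\gamma$. The reduced group $\cP_\gamma$ of this quotient has
an affine identity component $R_\gamma$ of dimension $d_\gamma$. If the
discriminant of $\gamma$ has valuation at most one, then $d_\gamma=0$
\cite{KL88,Bez96}, \cite[\S3]{Ngo10}.
\item\label{it:finite} The ind-scheme $\cX_\gamma$ is an increasing union of
$R_\gamma$-stable projective varieties $\cY$. Each $\cY$ meets $h\cY$ for
only finitely many $h\in\pi_0(\cP_\gamma)$, and the translates of a large
$\cY$ cover $\cX_\gamma$ \cite{KL88}.
\item\label{it:dense} If $\bK=L^+G$, then $\cP_\gamma$ has a dense orbit
\cite[\S\S3.10 and~4.16]{Ngo10}. Hence $V_\gamma^0=\Ql$ in this case.
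\item\label{it:criterion} A point $g\in LG/\bK$ lies in $\cX_\gamma$ if and
only if $\Ad(g^{-1})\fj_\gamma\subset\Lie\bK$ \cite[Lemme~3.5.3]{Ngo10},
\cite[proof of Lemma~3.2]{Yun26}.
\item\label{it:approx} There is an $N$ such that every $\gamma'$ with
$\chi(\gamma')\equiv\chi(\gamma)\bmod t^N$ is conjugate to an element
equivalent to $\gamma$ \cite[\S3.5]{Ngo10}, \cite[Lemma~3.2]{Yun26}.
\end{enumerate}
\end{proposition}

By~\ref{it:criterion}, equivalent elements have the same affine Springer
fiber.

\subsection{Hitchin fibers}\label{subsec:hitchin}

For $a\in\cA(k)$ let $Z$ be the reduced coarse space of $f^{-1}(a)$, and let
$\cP$ be the coarse group of the Picard stack of torsors under the regular
centralizer $J_a$. This group acts on $Z$ and has finitely many components,
and $\cK_a=H^*(Z)^{\pi_0(\cP)}$. With $S$ and $\gamma_v$ as in
\S\ref{subsec:setting}, put
\[
 \cX=\prod_{v\in S}\cX_{\gamma_v},\qquad R=\prod_{v\in S}R_{\gamma_v},\qquad
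 V=\bigotimes_{v\in S}V_{\gamma_v},\qquad \delta=\sum_{v\in S}d_{\gamma_v}.
\]
Gluing along the formal disks gives morphisms $\cX\to f^{-1}(a)$ and
$\cP_{\gamma_v}\to\cP$.

\begin{proposition}\label{prop:hitchin}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{it:support} The stack $\cM$ is smooth and Deligne--Mumford, $f$
is proper and flat, and $Z$ is projective. There is a decomposition
$\cK\cong\bigoplus_{i=0}^{2d}{}^p\cK^i[-\dim\cA-i]$, where ${}^p\cK^i$ is a
semisimple perverse sheaf all of whose constituents have support $\cA$
\cite[\S3.4 and Theorem~3.5]{Yun26}, \cite[Corollary~2.2.4]{Yun12}.
\item\label{it:cap} Cap product with $H_1(\cP^\circ)$ maps $P_i\cK_a$ into
$P_{i-1}\cK_a$ \cite[\S7.4]{Ngo10}.
\item\label{it:product} The map
$\cP\times^{\prod_v\cP_{\gamma_v}}\cX\to Z$ is bijective on geometric points
\cite[Proposition~4.15.1]{Ngo10}, \cite[Proposition~2.4.1]{Yun11}. The map
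$R\to\cP^\circ$ has finite kernel, its cokernel is an abelian variety $A$,
and $d=\dim A+\delta$ \cite[\S\S4.8--4.9]{Ngo10}.
\item\label{it:generic} For $a$ in a dense open subset of $\cA$, the section
$a$ is transverse to the discriminant and regular semisimple at $x$. Then
the cameral cover $\pi:\widetilde X\to X$ is smooth, all Higgs fields over
$a$ are everywhere regular, and $f^{-1}(a)$ is a disjoint union of $|\WG|$
torsors under the Picard stack. The group $\cP^\circ$ is an abelian variety,
and the canonical map $\pi^*J_a\to T$ identifies $H_1(\cP^\circ)$ with
$(H_1(\widetilde X)\otimes X_*(T))^{\WG}$ \cite[\S\S2.4, 4.7--4.8]{Ngo10}.
\item\label{it:globalize} Fix $v\in X$, $\gamma$ and $N$. If $\deg\cL$ is
large, some $a\in\cA(k)$ is congruent to $\chi(\gamma)$ modulo $t^N$ at $v$
and is transverse to the discriminant away from $v$
\cite[Lemma~3.8]{Yun26}.
\end{enumerate}
\end{proposition}

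By~\ref{it:support}, $\Gr^P_i\cK_a$ is the stalk of
${}^p\cK^i[-\dim\cA-i]$, so it lies in degrees at least $i$. In particular
$P_{-1}=0$, and all classes of degree zero lie in $P_0$.

\section{Filtrations determined by a commutator}\label{sec:linear}

In this section $U$ is a finite-dimensional $\Ql$-vector space with a finite
increasing filtration $P_\bullet$.

\begin{definition}\label{def:pair}
Two endomorphisms $E,F$ of $U$ form a \emph{Lefschetz pair with center $n$}
if $EP_i\subset P_{i+2}$, $FP_i\subset P_{i-2}$, and $[E,F]$ acts on
$\Gr^P_iU$ by $i-n$ for every $i$.
\end{definition}

The maps $e,f$ of degrees $\pm2$ induced on $\Gr^PU$ then form an
$\mathfrak{sl}_2$-triple with $h=[e,f]$. Thus
$e^i:\Gr^P_{n-i}U\to\Gr^P_{n+i}U$ is an isomorphism. If a subspace of $U$ is
stable under $E$ and $F$, they induce a Lefschetz pair on the quotient, for
the image filtration.

\begin{lemma}[cf.\ {\cite[\S8]{HMMS}, \cite[\S3]{Su26}}]\label{lem:eigen}
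For a Lefschetz pair with center $n$, the operator $H=[E,F]$ is
diagonalizable and $P_iU=\bigoplus_{m\le i-n}\ker(H-m)$.
\end{lemma}

\begin{proof}
The product of the operators $H-(j-n)$, over those $j\le i$ with
$\Gr^P_jU\ne0$, vanishes on $P_iU$ and is invertible on $U/P_iU$. Its kernel
is therefore $P_iU$. The product has no repeated factor.
\end{proof}

\begin{proposition}[Removing an exterior factor]\label{prop:remove}
Suppose that $U=\Lambda^*N\otimes V$ with $\dim N=2g$, and that $(E,F)$ is a
Lefschetz pair with center $n$. Assume that
\begin{enumerate}[label=(\alph*)]
\item $E=\omega\otimes1+1\otimes E_V$, where $\omega\in\Lambda^2N$ is
nondegenerate and acts by multiplication;
\item contraction with any element of $N^\vee$ maps $P_i$ into $P_{i-1}$.
\end{enumerate}
Put $P_iV=\{\xi:1\otimes\xi\in P_iU\}$, and let $F_V(\xi)$ be the component
of $F(1\otimes\xi)$ in $\Lambda^0N\otimes V$. Then
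\begin{equation}\label{eq:tensor}
 P_iU=\bigoplus_j\Lambda^jN\otimes P_{i-j}V,
\end{equation}
and $(E_V,F_V)$ is a Lefschetz pair on $V$ with center $n-g$.
\end{proposition}

\begin{proof}
For a contraction $\iota$, the commutator $[\iota,E]$ is multiplication by
$\iota\omega$, and these elements exhaust $N$. Multiplication by $N$
therefore maps $P_i$ into $P_{i+1}$. This gives the inclusion $\supset$
in~\eqref{eq:tensor}. Let $\theta_1,\dots,\theta_{2g}$ be a basis of $N$,
with dual contractions $\iota_j$. For a subset $I$ of the indices, the
operator $\bigl(\prod_j\iota_j\theta_j\bigr)\iota_I$ sends
$\sum_J\theta_J\otimes\xi_J$ to $\pm1\otimes\xi_I$. It maps $P_i$ into
$P_{i-|I|}$, which gives the other inclusion.

It follows that $E_VP_i\subset P_{i+2}$, that $F_VP_i\subset P_{i-2}$, and
that $\Gr^PU=\Lambda^*N\otimes\Gr^PV$. On this space $e=e_N+e_V$ and
$h=h_N+h_V$. Here $e_N=\omega$, the map $e_V$ is induced by $E_V$, and
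$h_N=j-g$ on $\Lambda^jN$, while $h_V=i-(n-g)$ on $\Gr^P_iV$. Contraction
$f_N$ with the bivector dual to $\omega$ completes $(e_N,h_N)$ to an
$\mathfrak{sl}_2$-triple.

Decompose $\Gr^PV$ into homogeneous Jordan blocks for $e_V$. Suppose that the
$h_V$-weights of one block are centered at $s$. By the Clebsch--Gordan rule,
its tensor product with $\Lambda^*N$ is a sum of homogeneous Jordan blocks
for $e$ centered at $s$. All such blocks of $\Gr^PU$ are centered at $0$, so
$s=0$. Hence $(e_V,h_V)$ extends to a triple $(e_V,h_V,f_V)$. The third member
of a triple is determined by the first two, so $f=f_N+f_V$. Since
$f_N(1)=0$, the operator $F_V$ induces $f_V$.
\end{proof}

\section{The abelian factor and the raising operator}\label{sec:factor}

We keep the notation of \S\ref{subsec:hitchin}. When $a$ has one singular
point, the material of this section is treated in \cite[\S3]{Yun26}. We give
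proofs for general $a$.

\begin{proposition}\label{prop:factor}
Pullback along the action map $\cP^\circ\times\cX\to Z$, followed by the
projection $H^*(\cX)\to H^*(\cX)_\pur$, induces an isomorphism of graded
rings $\sH_a\to H^*(A)\otimes V$.
\end{proposition}

\begin{proof}
Let $\cY\subset\cX$ be projective and $R$-stable, and put
$\widehat\cY=[(\cP^\circ\times\cY)/R]$. This is a proper Deligne--Mumford
stack over $A$. Its base change to $\cP^\circ$ is the product of $\cP^\circ$
with the quotient of $\cY$ by a finite subgroup of $R$. That subgroup acts
trivially on $H^*(\cY)$, because $R$ is connected. Since $\cP^\circ\to A$ has
connected fibers, the higher direct images of $\Ql$ on $A$ are constant.

The Leray spectral sequence of $\widehat\cY\to A$ thus begins with
$H^*(A)\otimes H^*(\cY)$. This page injects into the corresponding page for
$\cP^\circ\times\cY\to\cP^\circ$, which degenerates. So the first spectral
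sequence degenerates as well. Consider the map
\[
 H^j(\widehat\cY)\longrightarrow
 \bigoplus_iH^i(\cP^\circ)\otimes H^{j-i}(\cY)_\pur .
\]
The source has weights at most $j$ and the target has weights at least $j$.
By Proposition~\ref{prop:weights}\ref{it:group}, the map induces
\begin{equation}\label{eq:hatY}
 H^*(\widehat\cY)_\pur\longrightarrow H^*(A)\otimes H^*(\cY)_\pur .
\end{equation}
This is an isomorphism on the graded pieces of the Leray filtration, hence an
isomorphism.

Now take $\cY$ so large that $Z'=[(\cP\times\cY)/R]\to Z$ is surjective. The
stack $Z'$ is a finite disjoint union of translates of $\widehat\cY$. A stable
class on $Z$ is fixed by $\cP(k)$, so it has the same pullback to each of
them. By Proposition~\ref{prop:weights}\ref{it:descent} and~\eqref{eq:hatY},
the map $\sH_a\to H^*(A)\otimes H^*(\cX)_\pur$ is injective. Its image lies in
$H^*(A)\otimes V$, because each $\cP_{\gamma_v}$ acts on $Z$ through $\cP$.

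Conversely, by~\eqref{eq:hatY} an element of $H^*(A)\otimes V$ defines a
translation-invariant pure class on $Z'$. By
Propositions~\ref{prop:hitchin}\ref{it:product}
and~\ref{prop:asf}\ref{it:finite}, $Z'\times_ZZ'$ is covered by finitely many
stacks $[(\cP\times(\cY\cap h^{-1}\cY))/R]$, with
$h\in\prod_v\cP_{\gamma_v}(k)$. Their two maps to $Z'$ send $(p,w)$ to
$(p,w)$ and to $(ph^{-1},hw)$. The two pullbacks of our class agree,
by~\eqref{eq:hatY} for $\cY\cap h^{-1}\cY$ and the invariance of $V$. The
class therefore descends to $Z$, and the descended class is stable.
\end{proof}

Under this isomorphism, restriction to $\cX$ is the projection to
$H^0(A)\otimes V$. By associativity of the action, cap product with
$H_1(\cP^\circ)$ is contraction on $H^*(A)=\Lambda^*H^1(A)$.

Let $\eta_{\cM}\in H^2(\cM)$ be the first Chern class of the dual of
$\det R\Gamma(X,\ad\cE)$, where $\cE$ is the universal $G$-bundle. Let
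$\pi_\st$ be the projector onto $\cK$, and define the \emph{raising operator}
\[
 E=\pi_\st\circ(\eta_{\cM}\smile-):\cK\longrightarrow\cK[2].
\]

\begin{lemma}\label{lem:E}
There is a class $\omega\in H^2(A)$ such that $E=\omega\otimes1+1\otimes E_V$
on $\sH_a$. Here $E_V=\sum_v\eta_v$, and $\eta_v$ is the action of $\eta$ on
the factor $V_{\gamma_v}$.
\end{lemma}

\begin{proof}
The operator $E$ is multiplication by the stable part of $\eta_{\cM}|_Z$. Let
$Y=\prod_vY_v\to\cX$ be a product of maps from smooth connected projective
varieties. A point $p\in\cP(k)$ is a torsor that can be trivialized on the
disks at $S$. The determinant line on $\{p\}\times Y$ is therefore the
external product of the local determinant lines, for every $p$. By the seesaw
principle, the pullback of $\eta_{\cM}$ to $\cP\times Y$ is the sum of
$\sum_v\eta_v$ and a class from $\cP$.

Average over the components of $\cP$. We find that the stable part of
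$\eta_{\cM}$ differs from $1\otimes\sum_v\eta_v$ by an element of
$H^2(A)\otimes V^0$. The determinant line does not depend on the Borel
reduction at $x$. By Proposition~\ref{prop:asf}\ref{it:dense}, this element
therefore lies in $H^2(A)\otimes1$.
\end{proof}

\section{The lowering operator on the Hitchin complex}\label{sec:global}

\subsection{The Hecke cycle}\label{subsec:hecke}

In this subsection $X$ may be any smooth curve, and the marked point may be
absent. Let $\cG$ be the group scheme on $X$ that equals $G$ away from $x$ and
is the Iwahori model at $x$. A $G$-bundle with a Borel reduction at $x$ is a
$\cG$-torsor $\cE$. A compatible Higgs field is a section of
$\fg_{\cE}\otimes\cL$, where $\fg_{\cE}$ is the twist of $\Lie\cG$ by $\cE$.

Let $B$ be a smooth variety or Deligne--Mumford stack, and let $\cE$ be a
$\cG$-torsor on $B\times X$. The modifications $\cE'$ of $\cE_b$ at a varying
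point $q$ form an ind-projective family over $B\times X$ \cite{Gai01,Zhu14}.
Let $\Mod$ be the closure of the locus where $q\ne x$ and the modification has
type $\lambda$. It is projective over $B\times X$. Fix an integer $n$,
depending only on $G$ and $\lambda$, such that
$\fg_{\cE'}\supset\fg_{\cE}(-nq)$ on $\Mod$ and the $n$th congruence subgroup
at $q$ acts trivially on $\Mod$.

Let $\VV\to B\times X$ be the vector bundle whose fiber at $(b,q)$ is the
space of sections of $\fg_{\cE_b}\otimes\cL$ on the divisor $nq$. Let
$\VV^\rs$ be the open set where $q\ne x$ and the value of the jet at $q$ is
regular semisimple. The centralizer of such a jet is a maximal torus over
$nq$. A Borel subalgebra containing the value identifies this torus with $T$.
Lift the torus to the formal disk at $q$, and modify $\cE_b$ by
$\lambda(\epsilon)$, where $\epsilon$ is a uniformizer at $q$. Two lifts are
conjugate under the $n$th congruence subgroup, so the result is well defined.

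Since $\lambda$ has trivial stabilizer, the $|\WG|$ modifications are
distinct. They form a closed subspace of $\VV^\rs\times_{B\times X}\Mod$ that
is finite \'etale over $\VV^\rs$. Let
\[
 \fC\subset\VV\times_{B\times X}\Mod
\]
be its closure. \'Etale locally on $B\times X$ the torsor $\cE$ is trivial on
$nq$, and then $\fC$ is pulled back from a fixed scheme over $X$. The
formation of $\fC$ therefore commutes with base change in $B$. At each point of
$\fC$, all lifts of the jet are regular sections of $\fg_{\cE'}\otimes\cL$.
Indeed, this is a closed condition, and it holds over $\VV^\rs$.

A Higgs field on $\cE$ gives a section $s:B\times X\to\VV$. Define the
\emph{Hecke cycle}
\begin{equation}\label{eq:zeta}
 \Hk_B=s^{-1}(\fC),\qquad
 \zeta_B=s^![\fC]\in\mathrm{CH}_{\dim B+1}(\Hk_B).
\end{equation}
The projection $\Hk_B\to B\times X$ is projective. Each point of $\Hk_B$
defines a Higgs bundle $\cE'$ with the same characteristic as the original
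one. For a morphism $y:B'\to B$ of smooth bases we have
$y^!\zeta_B=\zeta_{B'}$, because refined Gysin maps commute.

\subsection{The operator}\label{subsec:operator}

Return to a projective curve $X$ and take $B=\cM$. Let $p:\Hk_{\cM}\to\cM$ be
the projection, and let $p'$ send a point to the modified Higgs bundle. Then
$fp=fp'$. Since $\cM$ is smooth, the class of $\zeta_{\cM}$ is a morphism
$p'^*\Ql\to p^!\Ql[-2]$. It induces
\[
 F^\raw:Rf_*\Ql\to Rf_*\Ql[-2],\qquad
 F=c^{-1}\pi_\st F^\raw:\cK\to\cK[-2].
\]
If $Y$ is smooth and proper and $y:Y\to f^{-1}(a)$ is a morphism, base change
gives
\begin{equation}\label{eq:test}
 y^*F^\raw(\xi)=p_*\bigl(\zeta_Y\frown p'^*\xi\bigr)\qquad(\xi\in H^*(Z)).
\end{equation}

\begin{lemma}[Smooth fibers]\label{lem:smooth}
For $a$ as in Proposition~\ref{prop:hitchin}\ref{it:generic}, the commutator
$[E,F]$ acts on $\cK^i_a$ by $i-d$.
\end{lemma}

\begin{proof}
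The stable cohomology of each of the $|\WG|$ torsors is
$\Lambda^*H^1(\cP^\circ)$. Let $\Theta$ be the intersection form on
$H_1(\widetilde X)$. The form $\Theta\otimes\kappa$ on
$H_1(\widetilde X)\otimes X_*(T)$ is symplectic and $\WG$-invariant. Let
$\Omega$ be its restriction to the invariants $H_1(\cP^\circ)$, and let
$\operatorname{pr}$ be the projector onto them. We write $\Theta^\vee$,
$\kappa^\vee$ and $\Omega^\vee$ for the dual tensors.

\emph{The lowering operator.} Take $Y=f^{-1}(a)$. The fibers of
$\Hk_Y\to Y\times X$ lie in affine Springer fibers of dimension zero, by
Proposition~\ref{prop:asf}\ref{it:R}. So $\zeta_Y$ is the closure of its
restriction to the regular semisimple locus of $X\setminus\{x\}$. Over that
locus $\Hk_Y$ is $Y\times\widetilde X$, and
\begin{equation}\label{eq:AJ}
 p'(w,\tilde q)=\AJ(\tilde q)\cdot w .
\end{equation}
Here $\AJ(\tilde q)$ is the $J_a$-torsor glued by $\lambda(\epsilon)$ at
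$q=\pi(\tilde q)$, using the identification of $J_a$ with $T$ near $q$ given
by $\tilde q$. The map $\AJ$ extends to $\widetilde X$, and $F^\raw$ is
contraction with $\AJ_*[\widetilde X]\in\Lambda^2H_1(\cP^\circ)$.

Up to sign, the $T$-torsor on $\widetilde X$ induced by $\AJ(\tilde q)$ has
divisor $\sum_{w\in\WG}w\lambda\cdot w\tilde q$. On $H_1$, the map $\AJ_*$ is
thus $\pm|\WG|\operatorname{pr}(-\otimes\lambda)$. The class of $\widetilde X$
in its Jacobian is $\Theta^\vee$. Since $\Theta^\vee$ is invariant, we may
replace $\lambda\otimes\lambda$ by its average over $\WG$ when computing the
image of this class. The reflection representation is irreducible, so that
average is $\kappa(\lambda,\lambda)\kappa^\vee/r$. Hence
\[
 \AJ_*[\widetilde X]=|\WG|^2\,\frac{\kappa(\lambda,\lambda)}r\,\Omega^\vee
 =c\,|\WG|\,\Omega^\vee .
\]

\emph{The raising operator.} Since $c_1(\ad\cE)=0$, the
Grothendieck--Riemann--Roch theorem shows that $|\WG|\eta_{\cM}$ is the class
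of the dual of $\det R\Gamma(\widetilde X,\pi^*\ad\cE)$. The Higgs field is
regular, so $\pi^*\cE$ has a canonical Borel reduction. Thus $\pi^*\ad\cE$ is
filtered, with graded pieces $r$ trivial lines and the root lines $L_\alpha$.

The dual of $\det R\Gamma(\widetilde X,L_\alpha)$ has class
$\Theta\otimes\alpha\otimes\alpha$, up to a multiple of the first Chern class
of $L_\alpha$ at a fixed point of $\widetilde X$. On an orbit of $\cP^\circ$,
the latter line is a constant line tensored with a multiplicative one. Its
Chern class is primitive in $H^2(\cP^\circ)$, hence zero. Summing over
$\alpha$ gives $|\WG|\eta_{\cM}=\Omega$ on each component.

Therefore $[E,F]$ is the commutator of multiplication by $\Omega$ with
contraction by $\Omega^\vee$. It acts on $\Lambda^i$ by $i-d$.
\end{proof}

\begin{theorem}\label{thm:global}
For every $a\in\cA(k)$, the operators $(E,F)$ form a Lefschetz pair with
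center $d$ on $\sH_a$. Define $P_\bullet V$ and $F_V$ as in
Proposition~\ref{prop:remove}. Then
\[
 P_i\sH_a=\bigoplus_jH^j(A)\otimes P_{i-j}V,
\]
and $(E_V,F_V)$ is a Lefschetz pair with center $\delta$ on $V$.
\end{theorem}

\begin{proof}
A morphism $\cK\to\cK[m]$ maps $P_i$ into $P_{i+m}$. By
Lemma~\ref{lem:smooth}, the endomorphism $[E,F]-(i-d)$ of ${}^p\cK^i$
vanishes on a dense open set. It therefore vanishes, by
Proposition~\ref{prop:hitchin}\ref{it:support}. Thus $(E,F)$ is a Lefschetz
pair on $\cK_a$. Both operators are defined by algebraic cycles, so they
descend to the pure quotient $\sH_a$.

We check the hypotheses of Proposition~\ref{prop:remove} with $N=H^1(A)$.
Hypothesis (b) is Proposition~\ref{prop:hitchin}\ref{it:cap}. For (a), by
Lemma~\ref{lem:E} it suffices to show that $\omega$ is nondegenerate. The
class $1$ is nonzero in $\Gr^P_0\sH_a$, so $E^d(1)\ne0$. Now $V$ lies in
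degrees at most $2\delta$, and $d=\dim A+\delta$. Hence
$\omega^{\dim A}\ne0$.
\end{proof}

\section{The local operator}\label{sec:local}

Fix $\gamma$, $\bK$ and a morphism $y:Y\to\cX_\gamma$, where $Y$ is smooth,
connected and projective. We define the two terms
of~\eqref{eq:local-formula}.

\subsection{The vertical term}\label{subsec:vertical}

Let $\cG$ be the group scheme on $\A^1=\Spec k[t]$ with parahoric $\bK$ at the
origin. The map $y$ defines a $\cG$-torsor $\cE$ on $Y\times\A^1$, trivialized
away from the origin, and $\gamma$ is a section of $\fg_{\cE}$ on
$Y\times\Spec\cO$. Form $\VV$ and $\fC$ as in \S\ref{subsec:hecke}, and base
change them to $D=\Spec k\tl q$. The jet $\gamma(q+\epsilon)\bmod\epsilon^n$
is a section of $\VV$ over $Y\times D$. Formula~\eqref{eq:zeta} gives a scheme
$\Hk_y$, projective over $Y\times D$, and a class $\zeta_y$ of dimension
$\dim Y+1$ on it.

Over the generic point of $D$ the section lies in $\VV^\rs$, so there $\Hk_y$
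is finite \'etale over $Y\times D$. Let $\Hk_y^\hor$ be the closure of the
generic fiber. Every irreducible subscheme of $\Hk_y$ of dimension
$\dim Y+2$ lies in the special fiber. So there is a unique class
$\zeta_y^\ver$ on the special fiber with
\begin{equation}\label{eq:hor-ver}
 \zeta_y=[\Hk_y^\hor]+\zeta_y^\ver .
\end{equation}
Concretely, $\zeta^\ver_y$ is the contribution of those components of the
normal cone of $\Hk_y$ in $\fC$ that lie over the closed point of $D$.

The reduced special fiber has a projection $p$ to $Y$. It also has a map $p'$
to $\cX_\gamma$, given by the modified torsor. Define
\begin{equation}\label{eq:ver}
 \Psi_y^\ver(\xi)=p_*\bigl(\zeta_y^\ver\frown p'^*\xi\bigr)\in H^{j-2}(Y)
 \qquad(\xi\in H^j(\cX_\gamma)).
\end{equation}
This map lowers weights by two and has a pure target. It therefore factors
through $H^j(\cX_\gamma)_\pur$.

\subsection{The index of a pole}\label{subsec:index}

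The next construction will be used both locally and globally. Let an
algebraic group $Q$ act on a projective variety $\cY$, and let $y:Y\to\cY$ be
a morphism. Consider the morphism
\[
 Y\times Q\longrightarrow Y\times\cY,\qquad(w,h)\longmapsto(w,h\cdot y(w)).
\]
We write $\Pi(\cY,Q)$ for this pair of spaces and $H^*(\Pi(\cY,Q))$ for its
relative cohomology \cite[\S6.3]{Del74}. Relative cohomology is functorial
for commutative squares, and there is an exact sequence
\[
 H^{j-1}(Y\times Q)\xrightarrow{\ \partial\ }H^j(\Pi(\cY,Q))
 \longrightarrow H^j(Y\times\cY)\longrightarrow H^j(Y\times Q).
\]
A \emph{trivialization} of $\xi\in H^j(\cY)$ is a preimage
$\tau\in H^j(\Pi(\cY,Q))$ of the class $1\otimes\xi-y^*\xi\otimes1$.

Let $C$ be a smooth curve, $C^\circ\subset C$ a dense open subset, and
$g:C^\circ\to Q$ a morphism. Let $\Gamma_g\subset Y\times C\times\cY$ be the
closure of the graph of $(w,z)\mapsto g(z)\cdot y(w)$. Denote its projections
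to $Y$ and $\cY$ by $p$ and $p'$. The maps $(p,p')$ and $1\times g$ give a
morphism of pairs $(\Gamma_g,Y\times C^\circ)\to\Pi(\cY,Q)$. A class
$\tau\in H^j(\Pi(\cY,Q))$ thus pulls back to a sum of classes $\tau_z$ on
$\Gamma_g$, supported on the fibers over the points $z\in C\setminus C^\circ$.
Define
\[
 \ind_z(g,\tau)=p_*\bigl([\Gamma_g]\frown\tau_z\bigr)\in H^{j-2}(Y).
\]
The index depends only on $g$ in an \'etale neighborhood of $z$. By the
projection formula, it can be computed on any proper modification of
$\Gamma_g$ that is an isomorphism over $C^\circ$.

\begin{lemma}\label{lem:index}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{it:sum} If $C$ is projective and $\tau$ is a trivialization of
$\xi$, then
$\sum_z\ind_z(g,\tau)=p_*\bigl([\Gamma_g]\frown p'^*\xi\bigr)$.
\item\label{it:residue} For $\nu\in H^{j-1}(Y\times Q)$, the index
$\ind_z(g,\partial\nu)$ is, up to a universal sign, the residue of
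$(1\times g)^*\nu$ along $Y\times\{z\}$.
\item\label{it:lower} If $\tau$ has weights less than $j$, then
$\ind_z(g,\tau)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the sum of the $\tau_z$ maps to $p'^*\xi-p^*y^*\xi$ in
$H^j(\Gamma_g)$. The second term contributes nothing, because
$p_*[\Gamma_g]=0$ for dimension reasons. In (ii), the class on $\Gamma_g$ is
pulled back from the pair $(Y\times C,Y\times C^\circ)$, where the index is
the residue map. In (iii), the index lowers weights by two and $H^{j-2}(Y)$
is pure.
\end{proof}

\subsection{The horizontal term}\label{subsec:horizontal}

Let $k\lr u$, with $u^m=t$, be the splitting field of $T_\gamma$. The orbit
$\WG\lambda$ determines a set $M$ of $|\WG|$ cocharacters of $T_\gamma$ over
$k\lr u$, and their sum is zero. The element $u-z$ is a unit of
$k[z^{\pm1}]\tl u$. So for $\mu\in M$ the formula
\begin{equation}\label{eq:rho}
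 \rho_\mu(z)=\Nm_{k\lr u/k\lr t}\ \mu\Bigl(\frac{u-1}{u-z}\Bigr)
\end{equation}
defines a morphism $\Gm\to LT_\gamma$ with $\rho_\mu(1)=1$. We regard it as a
morphism $\Gm\to R_\gamma$. It is a version of Contou-Carr\`ere's local
Abel--Jacobi map \cite{CC94}. Note that
\begin{equation}\label{eq:rho-product}
 \prod_{\mu\in M}\rho_\mu=1 .
\end{equation}

Choose an $R_\gamma$-stable projective $\cY\subset\cX_\gamma$ containing
$y(Y)$. Every $\xi\in H^j(\cY)$ has a trivialization for $\Pi(\cY,R_\gamma)$.
Indeed, the pullback of $1\otimes\xi-y^*\xi\otimes1$ to $Y\times R_\gamma$ has
weights at most $j$. It therefore lies in $H^j(Y)$, by
Proposition~\ref{prop:weights}\ref{it:group}, and it vanishes on
$Y\times\{1\}$. Choose a trivialization $\tau$, take $C=\A^1$, and define
\begin{equation}\label{eq:hor}
 \Psi_y^\hor(\xi)=\frac1m\sum_{\mu\in M}\ind_0(\rho_\mu,\tau).
\end{equation}

\begin{lemma}\label{lem:hor}
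The class $\Psi_y^\hor(\xi)$ is independent of $\tau$ and $\cY$, and depends
only on the image of $\xi$ in $H^j(\cY)_\pur$.
\end{lemma}

\begin{proof}
Two trivializations differ by a class $\partial\nu$. By
Lemma~\ref{lem:index}\ref{it:residue}, only the K\"unneth component of $\nu$
in $H^{j-2}(Y)\otimes H^1(R_\gamma)$ contributes to the indices. Every
$\theta\in H^1(R_\gamma)$ is primitive, so~\eqref{eq:rho-product} gives
$\sum_\mu\rho_\mu^*\theta=0$. This proves independence of $\tau$. A
trivialization for a larger $\cY$ restricts to one for a smaller $\cY$, with
the same indices. Finally, if $\xi$ has weights less than $j$, strictness
gives a trivialization with weights less than $j$. Then
Lemma~\ref{lem:index}\ref{it:lower} applies.
\end{proof}

We have now defined
\[
 \Psi_y=c^{-1}(\Psi_y^\hor+\Psi_y^\ver):
 H^j(\cX_\gamma)_\pur\longrightarrow H^{j-2}(Y).
\]
Its construction is compatible with conjugation of $\gamma$.

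\subsection{Equivalent elements}\label{subsec:equivalent}

A given $\gamma$ can be globalized only after a perturbation, so we need the
following lemma.

\begin{lemma}\label{lem:equivalent}
Equivalent elements $\gamma_0$ and $\gamma_1$ define the same maps $\Psi_y$.
\end{lemma}

\begin{proof}
The horizontal term depends only on $\cX_\gamma$, $T_\gamma$ and $J_\gamma$,
which are the same for both elements. For the vertical term, conjugate
$\gamma_0$ into the Kostant section. Then the common lattice
$\fj=\fj_{\gamma_0}=\fj_{\gamma_1}$ is $\fg(\cO)\cap\Lie T_{\gamma_0}$.

Put $\gamma_b=(1-b)\gamma_0+b\gamma_1\in\fj$. The gradients of the basic
invariants at $\gamma_b$ lie in $\fj$. Their determinant in a basis of $\fj$
is a series $\Delta(b,t)\in k[b]\tl t$, and it is a unit for $b=0,1$. Let
$B\subset\A^1$ be the open set $\Delta(b,0)\ne0$. The discriminant of
$\gamma_b$ is a fixed nonzero multiple of $\Delta(b,t)^2$. For $b\in B$, the
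element $\gamma_b$ is therefore regular semisimple with $\fj_{\gamma_b}=\fj$.
By Proposition~\ref{prop:asf}\ref{it:criterion},
$\cX_{\gamma_b}=\cX_{\gamma_0}$.

Carry out the construction of \S\ref{subsec:vertical} over the open subset
$\Delta(b,q)\ne0$ of $B\times Y\times D$. This subset contains the whole fiber
$q=0$ and the fibers $b=0,1$. For $q\ne0$ the modifications are given by the
cocharacters in $M$, so they do not depend on $b$. The Hecke cycle of the
family is therefore the sum of the restriction of $[B\times\Hk_y^\hor]$ and a
class $\zeta^\ver$ supported over $q=0$.

By uniqueness in~\eqref{eq:hor-ver}, the Gysin restrictions of $\zeta^\ver$ to
$b=0$ and $b=1$ are the vertical classes for $\gamma_0$ and $\gamma_1$. The
support of $\zeta^\ver$ is closed in $B\times Y\times\cY$, for a large
projective $\cY\subset\cX_{\gamma_0}$. Since $B$ is connected, the two
restrictions have the same homology class in $Y\times\cY$. They therefore
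define the same map~\eqref{eq:ver}.
\end{proof}

\section{Localization of the lowering operator}\label{sec:localization}

Let $a\in\cA(k)$ be arbitrary, and let $\widetilde X$ now denote the
normalization of its cameral cover. The construction in~\eqref{eq:AJ} gives a
morphism $\AJ$ to $\cP$ from the part of $\widetilde X$ over $X\setminus S$.

\subsection{The poles of the Abel--Jacobi map}\label{subsec:poles}

Fix $v\in S$, and use the notation of \S\ref{subsec:horizontal} for
$\gamma=\gamma_v$. Consider the pairs $(\tilde v,z)$, where
$\tilde v\in\widetilde X$ lies over $v$ and $z$ is a formal coordinate at
$\tilde v$ with $z^m=t$. Each $\tilde v$ has $m$ such coordinates. Setting
$z=u$ identifies these pairs with the lifts of $\Spec k\lr u\to X$ to the
cameral cover. Each lift identifies $T_\gamma$ with $T$ over $k\lr u$, and so
turns $\lambda$ into an element $\mu\in M$. This is a bijection between the
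pairs and $M$.

\begin{lemma}\label{lem:poles}
Let $(\tilde v,z)$ correspond to $\mu$. There is a rational function $z'$ on
$\widetilde X$, which is a local coordinate at $\tilde v$, such that
\[
 \AJ=\beta\cdot\rho_\mu(z')
\]
for a rational map $\beta$ from $\widetilde X$ to $\cP$ that is regular at
$\tilde v$.
\end{lemma}

\begin{proof}
On $X\times\Spec k\tl z$ consider the constant section $v$ and the section $q$
given by $t=z^m$. The completion along their union has coordinate ring
$k\tl{t,z}$, and the union has equation $t(t-z^m)=0$. The function
$(u-z)/(u-1)$ is a unit of $k\tl{u,z}[1/t(t-z^m)]$. Hence
\[
 \sigma=\Nm\,\mu\Bigl(\frac{u-z}{u-1}\Bigr)\in
 T_\gamma\bigl(k\tl{t,z}[1/t(t-z^m)]\bigr).
\]
Use $\sigma$ to glue the trivial $J_a$-torsors on the completion and on the
complement of the two sections \cite{BL95}. This gives a point
$\beta_0\in\cP(k\tl z)$.

Over $k\lr z$ the two sections are disjoint. So $\beta_0$ is the product of
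the torsors glued by the expansions of $\sigma$ at $v$ and at $q$. The
expansion at $v$ is $\rho_\mu(z)^{-1}$. At $q$, the norm is a product over the
$m$ branches of $u$. On the branch $u\equiv z$ the function $u-z$ is a
uniformizer, and on the other branches it is a unit. The expansion at $q$ is
thus $\mu(\epsilon)$ times an integral element, and it defines $\AJ$.
Therefore $\AJ=\beta_0\cdot\rho_\mu(z)$ in $\cP(k\lr z)$.

Finally, the subgroup $R_\gamma(k\tl z)$ is open in $R_\gamma(k\lr z)$ for the
$z$-adic topology, and $\rho_\mu$ is continuous. If $z'$ is a rational
function that agrees with $z$ to high order, then $\rho_\mu(z)/\rho_\mu(z')$
is integral.
\end{proof}

\subsection{The residue theorem}\label{subsec:residue}

\begin{theorem}\label{thm:localization}
For each $v\in S$, let $y_v:Y_v\to\cX_{\gamma_v}$ be a morphism from a smooth
connected projective variety. Let $y:Y=\prod_vY_v\to\cX$ be their product.
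Then, as maps $V\to H^*(Y)$,
\begin{equation}\label{eq:localization}
 y^*\circ F_V=\sum_{v\in S}\Psi_{y_v}\otimes\bigotimes_{v'\ne v}y_{v'}^* .
\end{equation}
\end{theorem}

\begin{proof}
Let $\xi\in V^j$, and choose a class $\hat\xi\in\cK_a^j$ whose image in
$\sH_a$ is $1\otimes\xi$. Then $y^*F_V(\xi)=y^*F(\hat\xi)$, and
$\hat\xi|_{\cX}$ has pure part $\xi$. We first compute $y^*F^\raw(\hat\xi)$
using~\eqref{eq:test}. As in~\eqref{eq:hor-ver},
\[
 \zeta_Y=[\Hk_Y^\hor]+\sum_{v\in S}\zeta_v^\ver,
\]
where $\Hk_Y^\hor$ is the closure of the part over $X\setminus S$ and
$\zeta_v^\ver$ is supported over $v$. Write $Y^v=\prod_{v'\ne v}Y_{v'}$ and
$y^v=\prod_{v'\ne v}y_{v'}$.

\emph{1. The vertical terms.} Base change along the map $D\to X$ given by the
formal coordinate at $v$. The spaces $\VV$ and $\fC$ and the section $s$ then
depend only on the restriction of the family of Higgs bundles to the formal
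disk at $v$. They become the products of $Y^v$ with the data of
\S\ref{subsec:vertical} for $y_v$. Normal cones commute with flat base change,
and $D\to X$ induces isomorphisms on all infinitesimal neighborhoods of $v$.
Hence $\zeta_v^\ver=\zeta_{y_v}^\ver\times[Y^v]$. This class contributes
$(\Psi_{y_v}^\ver\otimes y^{v*})(\xi)$.

\emph{2. A global trivialization.} We apply \S\ref{subsec:index} to the action
of $\cP$ on $Z$. By Proposition~\ref{prop:factor}, the pullback of $\hat\xi$
to $Y\times\cP^\circ$ is $y^*\xi\otimes1$. The same holds on the other
components of $Y\times\cP$, because $\hat\xi$ is stable. So $\hat\xi$ has a
trivialization $\hat\tau\in H^j(\Pi(Z,\cP))$.

Choose $R_{\gamma_v}$-stable projective varieties $\cY_v\supset y_v(Y_v)$, and
put $\cY=\prod_v\cY_v$. The action and the group law give a morphism of pairs
\[
 \operatorname{act}:\cP\times\Pi(\cY,R)\longrightarrow\Pi(Z,\cP).
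\]
For $h\in\cP(k)$, the restriction $\tau_h$ of $\operatorname{act}^*\hat\tau$
to $\{h\}\times\Pi(\cY,R)$ is a trivialization of $\hat\xi|_{\cY}$. It depends
only on the component of $h$. Put $\tau=\tau_1$. Then
$\tau_h-\tau=\partial\nu_h$ for some $\nu_h\in H^{j-1}(Y\times R)$.

By Proposition~\ref{prop:weights}\ref{it:group}, the class $\nu_h$ is the
pullback of a class on $Y\times h\cP^\circ$. Subtract the boundaries of these
classes from $\hat\tau$, one for each component. We then have $\tau_h=\tau$
for all $h$. By the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
 \operatorname{act}^*\hat\tau\in1\otimes\tau+
 H^{>0}(\cP)\otimes H^*(\Pi(\cY,R)).
\end{equation}

\emph{3. The horizontal term as a sum of indices.} Over $X\setminus S$, the
space $\Hk_Y$ is $Y\times\widetilde X$ and $p'$ is given by~\eqref{eq:AJ}. The
varieties $\Hk_Y^\hor$ and $\Gamma_{\AJ}$ therefore define the same cycle on
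$Y\times Z$. By Lemma~\ref{lem:index}\ref{it:sum}, the horizontal term
contributes
\[
 \sum_{v\in S}\ \sum_{\tilde v\mapsto v}\ind_{\tilde v}(\AJ,\hat\tau).
\]

\emph{4. Each index is local.} Write $\AJ=\beta\cdot\rho_\mu(z')$ as in
Lemma~\ref{lem:poles}. Let $C$ be a small open neighborhood of $\tilde v$ on
which $\beta$ is regular and $z'$ is \'etale, and put
$C^\circ=C\setminus\{\tilde v\}$. Let $\Gamma\subset Y\times C\times\cY$ be
the graph closure for $\rho_\mu(z'):C^\circ\to R$. Translation by $\beta$
gives a proper map $\Gamma\to\Gamma_{\AJ}|_C$ that is an isomorphism over
$C^\circ$. So we may compute the index on $\Gamma$.

The resulting morphism of pairs factors as
\[
 (\Gamma,Y\times C^\circ)\longrightarrow\cP\times\Pi(\cY,R)
 \xrightarrow{\ \operatorname{act}\ }\Pi(Z,\cP),
\]
where the map to $\cP$ is $\beta$. This map is constant on the fiber of
$\Gamma$ over $\tilde v$. Hence the pullback of $H^{>0}(\cP)$ annihilates
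every class supported on that fiber. By~\eqref{eq:kunneth},
\[
 \ind_{\tilde v}(\AJ,\hat\tau)=\ind_0(\rho_\mu,\tau).
\]
Each $\tilde v$ corresponds to $m$ elements of $M$. So the points over $v$
contribute $m^{-1}\sum_{\mu\in M}\ind_0(\rho_\mu,\tau)$.

The maps $\rho_\mu$ take values in the factor $R_{\gamma_v}$. These indices
therefore depend only on the restriction of $\tau$ to
$\Pi(\cY_v,R_{\gamma_v})\times Y^v$, where $Y^v$ is embedded by the graph of
$y^v$. Expand this restriction in a basis of $H^*(Y^v)$. Its coefficients are
trivializations of the coefficients of $(1\otimes y^{v*})(\hat\xi|_{\cY})$. By
Lemma~\ref{lem:hor}, the contribution of the points over $v$ is
$(\Psi_{y_v}^\hor\otimes y^{v*})(\xi)$.

\emph{5. The stable projector.} We have shown that
$c^{-1}y^*F^\raw(\hat\xi)$ is the right side of~\eqref{eq:localization}
applied to $\xi$. Replace $y:Y\to f^{-1}(a)$ by its translate under a
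$J_a$-torsor $h$. The translated family is isomorphic to the original one on
each disk at $S$. On both the vertical and the horizontal parts, the map $p'$
is replaced by its composite with $h$. Since $h^*\hat\xi=\hat\xi$, the result
is unchanged. Averaging over $\pi_0(\cP)$ gives the same value for
$y^*F(\hat\xi)$.
\end{proof}

\begin{corollary}\label{cor:sum}
For each $v\in S$ there is a unique operator $F_{\gamma_v}$ on $V_{\gamma_v}$
satisfying~\eqref{eq:local-formula}, and $F_V=\sum_vF_{\gamma_v}$.
\end{corollary}

\begin{proof}
Uniqueness follows from Proposition~\ref{prop:weights}\ref{it:descent}. For
existence, tensor $\xi\in V_{\gamma_v}$ with the class $1$ in all other
factors and apply $F_V$. Then restrict each of the other factors to a point.
The result lies in $V_{\gamma_v}$. The maps $\Psi$ kill $1$ for degree reasons,
so Theorem~\ref{thm:localization} shows that this class has the pullbacks
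$\Psi_{y_v}(\xi)$. The last assertion follows from~\eqref{eq:localization},
since the product maps $y$ detect all classes in $V$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

By Lemma~\ref{lem:E} and Corollary~\ref{cor:sum}, for every $a\in\cA(k)$ we
have $[E_V,F_V]=\sum_vH_{\gamma_v}$. By Theorem~\ref{thm:global} and
Lemma~\ref{lem:eigen}, this operator is diagonalizable and
\begin{equation}\label{eq:final}
 P_iV=\bigoplus_{m\le i-\delta}\ker\Bigl(\sum_{v\in S}H_{\gamma_v}-m\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose $N$ as in Proposition~\ref{prop:asf}\ref{it:approx}. Then choose a
curve, a point $v_0$ and a section $a$ as in
Proposition~\ref{prop:hitchin}\ref{it:globalize}. Take $x=v_0$ if $\bK=\bI$,
and $x\ne v_0$ otherwise. The element $\gamma_{v_0}$ is conjugate to an
element equivalent to $\gamma$. Conjugation preserves $\eta$, because $LG$ is
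connected. By Lemma~\ref{lem:equivalent}, we may therefore assume that
$\gamma=\gamma_{v_0}$. Corollary~\ref{cor:sum} now gives the existence and
uniqueness of $F_\gamma$.

For $v\ne v_0$ we have $d_{\gamma_v}=0$, so $\eta$ and $F_{\gamma_v}$ vanish on
$V_{\gamma_v}$. Thus $\delta=d_\gamma$, and $(V,E_V,F_V)$ is a direct sum of
copies of $(V_\gamma,\eta,F_\gamma)$. By~\eqref{eq:final}, $H_\gamma$ is
diagonalizable with integer eigenvalues, and $P_\bullet V$ is the direct sum of
the filtrations $P_\bullet^\loc$. So $(\eta,F_\gamma)$ is a Lefschetz pair for
$P_\bullet^\loc$, with center $d_\gamma$. Since $P_{-1}V=0$ and
$V^0\subset P_0V$, all eigenvalues are at least $-d_\gamma$, with equality on
$V_\gamma^0$. The upper bound follows from the Lefschetz isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Theorem~\ref{thm:A}, each $H_{\gamma_v}$ is diagonalizable. The eigenspaces
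of their sum are thus sums of tensor products of eigenspaces. Since
$\delta=\sum_vd_{\gamma_v}$, formula~\eqref{eq:final} says that $P_\bullet V$
is the tensor product of the filtrations $P^\loc_\bullet V_{\gamma_v}$.
Theorem~\ref{thm:global} then gives~\eqref{eq:thmB}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
For Yun's global data, $V_{\gamma_v}=\Ql$ at all $v\ne x$, by
Proposition~\ref{prop:asf}\ref{it:R} and~\ref{it:dense}. He identifies
$V_{\gamma_x}$ with $V_\gamma$ by a conjugation as in
Proposition~\ref{prop:asf}\ref{it:approx}. By Lemma~\ref{lem:equivalent}, this
identification preserves $P_\bullet^\loc$. Theorem~\ref{thm:B} therefore reads
\[
 P_i\sH_a=\bigoplus_jH^j(A)\otimes P^\loc_{i-j}V_\gamma .
\]
The filtration induced on the factor $V_\gamma$ is $P_\bullet^\loc$. This holds
whether that factor is realized as a subspace or as a quotient, and in the
bottom degree of $H^*(A)$ or, after shifting the index by $2\dim A$, in the top
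degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
In the proof of Theorem~\ref{thm:A}, the filtration $P^\loc_\bullet$ was
recovered from $P_\bullet\sH_a$. The latter involves none of the choices
$\lambda$, $n$ and $u$. Conjugation preserves $\eta$ and $F_\gamma$. A unit
multiple of $\gamma$ is equivalent to $\gamma$, so Lemma~\ref{lem:equivalent}
applies to it.

An automorphism of $\cO$ preserves conjugacy and equivalence. To prove the last
assertion, we may therefore assume that $\gamma=\gamma_{v_0}$ as in the proof of
Theorem~\ref{thm:A}. Its transform is then the expansion of the same Higgs field
in another formal coordinate at $v_0$. The two affine Springer fibers are
identified compatibly with their maps to $Z$. Theorem~\ref{thm:B}, applied in
each coordinate, shows that their filtrations correspond.
\end{proof}

\begin{thebibliography}{HMMS}

\bibitem[Bez96]{Bez96}
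R.~Bezrukavnikov, \emph{The dimension of the fixed point set on affine flag
manifolds}, Math. Res. Lett. \textbf{3} (1996), 185--189.

\bibitem[BL95]{BL95}
A.~Beauville and Y.~Laszlo, \emph{Un lemme de descente},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{320} (1995), 335--340.

\bibitem[CC94]{CC94}
C.~Contou-Carr\`ere, \emph{Jacobienne locale, groupe de bivecteurs de Witt
universel, et symbole mod\'er\'e},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{318} (1994), 743--746.

\bibitem[Del74]{Del74}
P.~Deligne, \emph{Th\'eorie de Hodge.~III},
Publ. Math. IH\'ES \textbf{44} (1974), 5--77.

\bibitem[Del75]{Del75}
P.~Deligne, \emph{Poids dans la cohomologie des vari\'et\'es alg\'ebriques},
Proceedings of the International Congress of Mathematicians (Vancouver, 1974),
Vol.~1, 1975, 79--85.

\bibitem[dJ96]{dJ96}
A.~J.~de~Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

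\bibitem[Ful98]{Ful98}
W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, Berlin, 1998.

\bibitem[Gai01]{Gai01}
D.~Gaitsgory, \emph{Construction of central elements in the affine Hecke
algebra via nearby cycles}, Invent. Math. \textbf{144} (2001), 253--280.

\bibitem[HMMS]{HMMS}
T.~Hausel, A.~Mellit, A.~Minets and O.~Schiffmann,
\emph{$P=W$ via $\mathcal H_2$}, arXiv:2209.05429v2.

\bibitem[KL88]{KL88}
D.~Kazhdan and G.~Lusztig, \emph{Fixed point varieties on affine flag
manifolds}, Israel J. Math. \textbf{62} (1988), 129--168.

\bibitem[MS13]{MS13}
L.~Migliorini and V.~Shende, \emph{A support theorem for Hilbert schemes of
planar curves}, J. Eur. Math. Soc. \textbf{15} (2013), 2353--2367.

\bibitem[MY14]{MY14}
D.~Maulik and Z.~Yun, \emph{Macdonald formula for curves with planar
singularities}, J. Reine Angew. Math. \textbf{694} (2014), 27--48.

\bibitem[Ng\^o10]{Ngo10}
B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie},
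Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Ols15]{Ols15}
M.~Olsson, \emph{Borel--Moore homology, Riemann--Roch transformations, and
local terms}, Adv. Math. \textbf{273} (2015), 56--123.

\bibitem[OY16]{OY16}
A.~Oblomkov and Z.~Yun, \emph{Geometric representations of graded and rational
Cherednik algebras}, Adv. Math. \textbf{292} (2016), 601--706.

\bibitem[Pol07]{Pol07}
A.~Polishchuk, \emph{Lie symmetries of the Chow group of a Jacobian and the
tautological subring}, J. Algebraic Geom. \textbf{16} (2007), 459--476.

\bibitem[Ren18]{Ren18}
J.~V.~Rennemo, \emph{Homology of Hilbert schemes of points on a locally planar
curve}, J. Eur. Math. Soc. \textbf{20} (2018), 1629--1654.

\bibitem[Su26]{Su26}
T.~Su, \emph{The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[Vis89]{Vis89}
A.~Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli
spaces}, Invent. Math. \textbf{97} (1989), 613--670.

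\bibitem[Yua26]{Yua26}
Y.~Yuan, \emph{Lefschetz filtration and perverse filtration on the compactified
Jacobian}, arXiv:2603.07193.

\bibitem[Yun11]{Yun11}
Z.~Yun, \emph{Global Springer theory}, Adv. Math. \textbf{228} (2011),
266--328.

\bibitem[Yun12]{Yun12}
Z.~Yun, \emph{Langlands duality and global Springer theory},
Compos. Math. \textbf{148} (2012), 835--867.

\bibitem[Yun26]{Yun26}
Z.~Yun, \emph{Perverse filtration on the cohomology of affine Springer fibers},
arXiv:2606.01507.

\bibitem[Zhu14]{Zhu14}
X.~Zhu, \emph{On the coherence conjecture of Pappas and Rapoport},
Ann. of Math. (2) \textbf{180} (2014), 1--85.

\end{thebibliography}
\end{document}
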